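\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{sublemma}[equation]{Sublemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remarks}[equation]{Remarks}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{question}[equation]{Question}

\newcommand{\GG}{\mathsf{G}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Grothendieck groups of group algebras]{Amenability, the Cartan map and Grothendieck groups of group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

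\begin{abstract}
We study the Grothendieck group $\GG_0(\CC G)$ of all finitely generated modules over the group algebra of a group $G$. First we show that it is zero if and only if $G$ is not amenable. This proves a conjecture of L\"uck and answers a question of L\"uck and Reich; the vanishing is new even for free groups. In fact, when $G$ is not amenable, the groups $\GG_n$ vanish for every $n\geq 0$ and every crossed product of $G$ over every ring.

In the final section we turn to amenable groups whose finite subgroups have bounded order, for which L\"uck and Reich asked whether $\KK_0(\CC G)\to\GG_0(\CC G)$ is an isomorphism. We show that injectivity and surjectivity both fail among finitely generated metabelian groups.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
This paper settles three linked problems about the Grothendieck group $\GG_0(\CC G)$ of the category of finitely generated modules over a group algebra. The terminology is explained in \S\ref{notation}.

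The first is the following conjecture of L\"uck \cite[Conjecture~9.67]{L2}.

\begin{conjecture}\label{luck}
A group $G$ is amenable if and only if $[\CC G]\neq 0$ in $\GG_0(\CC G)$.
\end{conjecture}

Using von Neumann dimension, L\"uck \cite{L1} showed in 1998 that $[\CC G]$ has infinite order when $G$ is amenable, and Elek \cite{El} obtained the same conclusion over any field for finitely generated amenable groups. In the other direction, L\"uck proved that $[\CC G]=0$ whenever $G$ contains a non-abelian free group \cite{L1}, \cite[Theorem~9.66]{L2}. To our knowledge this is the best previous result. It says nothing about non-amenable groups without free subgroups, nor about the classes of general modules.

The other two problems come from the survey of L\"uck and Reich \cite[\S3.1.2]{LR}, where they appear as statements to which no counterexample is known.

\begin{question}\label{LRqn}
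Let $G$ be a group.
\begin{enumerate}
\item[(1)] If $G$ is not amenable, is $\GG_0(\CC G)=0$? Is this true at least for the free group of rank two?
\item[(2)] If $G$ is amenable and its finite subgroups have bounded order, is the Cartan map $\KK_0(\CC G)\to\GG_0(\CC G)$ an isomorphism?
\end{enumerate}
\end{question}

Our starting point is the argument by which Bell, Brown and Stafford \cite[\S\S3--4]{BBS} deduce amenability from finiteness conditions on a group algebra $kG$. By work of Bartholdi \cite{BK} and of Kropholler and Lorensen \cite[Theorem~A]{KrL}, if $G$ is not amenable then, for some $N$, there is an embedding of modules
\begin{equation}\label{into}
kG^{\oplus(N+1)}\ \hookrightarrow\ kG^{\oplus N}.
\end{equation}
No finite, positive and monotone measure of size can then be additive on free modules. In \cite{BBS} the measure is uniform dimension, while in \cite[Corollary~A]{KrL} von Neumann dimension is used to prove a different conjecture of L\"uck.

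The group $\GG_0$ governs additive functions with values in \emph{arbitrary} abelian groups. Here monotonicity is not available, and on its face \eqref{into} says only that the cokernel has class $-[kG]$. We use it instead to embed every countably generated module in a finitely generated one, which allows an Eilenberg swindle to be carried out inside $\GG_0$. In \S\ref{nonamen} this yields:

\begin{theorem}\label{introA} {\rm(See Theorem~\ref{main}.)}
Let $G$ be a non-amenable group, $\Lambda$ any ring and $\Lambda\ast G$ any crossed product. Then $\GG_n(\Lambda\ast G)=0$ for all $n\geq 0$. In particular, Conjecture~\ref{luck} is true and Question~\ref{LRqn}(1) has a positive answer.
\end{theorem}

The coefficient ring in \cite{KrL} is required to be a domain. To reach the generality of Theorem~\ref{introA} we remove that hypothesis for crossed products, in Proposition~\ref{embed}.

\medskip

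Question~\ref{LRqn}(2) is the subject of \S\ref{cartan}. It has a positive answer when $G$ is polycyclic-by-finite, as $\CC G$ is then noetherian of finite global dimension. The bound on finite subgroups is imposed because $\GG_0(\CC G)$ is uncountable when $G$ is a countably infinite elementary abelian $2$-group; see \cite[\S3.1.2]{LR}. We show that this bound does not suffice.

\begin{theorem}\label{introB} {\rm(See Theorems~\ref{notinj} and~\ref{notsurj}.)}
Question~\ref{LRqn}(2) has a negative answer. More precisely:
\begin{enumerate}
\item[(1)] There is a finitely generated metabelian group, with a torsion-free subgroup of index $6$, for which the kernel of the Cartan map contains an element of infinite order.
\item[(2)] For the torsion-free metabelian group $\langle x,t \mid txt^{-1}=x^{\ell}\rangle$, where $\ell\geq2$, the cokernel of the Cartan map contains a free abelian group of rank $2^{\aleph_0}$.
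\end{enumerate}
\end{theorem}

Theorems~\ref{introA} and~\ref{introB}(1) both depend on assigning a class in $\GG_0$ to certain infinitely generated modules. This is done, for arbitrary rings, in \S\ref{sub}.

\subsection{Notation}\label{notation}
Rings have an identity, modules are left modules and $k$ denotes a field. The direct sum of countably infinitely many copies of a module $M$ is written $M^{(\infty)}$.

Let $R$ be a ring. The finitely generated $R$-modules form an exact category $\mathcal{M}(R)$, whose exact sequences are the short exact sequences $0\to M'\to M\to M''\to0$ in which \emph{all three} terms are finitely generated. Its Quillen $K$-groups \cite{Q} are denoted by $\GG_n(R)$. Thus $\GG_0(R)$ has a generator $[M]$ for each isomorphism class in $\mathcal{M}(R)$, and a relation $[M]=[M']+[M'']$ for each such sequence. The \emph{Cartan map} $\KK_0(R)\to\GG_0(R)$ sends the class of a finitely generated projective module $P$ to $[P]$. If $R\to R'$ is a homomorphism making $R'$ a flat right $R$-module, then $R'\otimes_R-$ induces a homomorphism $\GG_0(R)\to\GG_0(R')$.

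A \emph{crossed product} $\Lambda\ast G$ is a $G$-graded ring with identity component $\Lambda$ which has a unit $\overline{g}$ of degree $g$ for each $g\in G$. The group ring $\Lambda G$ is an example.

We use amenability through F\o lner's criterion \cite{Fo}. If $G$ is amenable, there is a net $(F_i)$ of non-empty finite subsets of $G$ such that
\begin{equation}\label{folner}
|F_iS\setminus F_i|/|F_i|\ \longrightarrow\ 0\qquad\text{for every finite }S\subseteq G.
\end{equation}
If $G$ is not amenable, there are a finite set $S_0\subseteq G$ and $\varepsilon>0$ such that
\begin{equation}\label{expand}
|FS_0|\ \geq\ (1+\varepsilon)|F|\qquad\text{for every finite }F\subseteq G.
\end{equation}

\section{Submodules of finitely generated modules}\label{sub}

The aim of this section is Theorem~\ref{vanish}, a vanishing criterion for the groups $\GG_n(R)$. Throughout, $R$ is an arbitrary ring.

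\begin{definition}\label{subdefn}
An $R$-module $X$ is \emph{subfinite} if it embeds in a finitely generated module $Y$. In this case, identifying $X$ with its image, we set
$$\langle X\rangle\ :=\ [Y]-[Y/X]\ \in\ \GG_0(R).$$
\end{definition}

The first part of the next lemma is proved by dualising the usual argument for Schanuel's Lemma.

\begin{lemma}\label{class}
Let $X$ be a subfinite module.
\begin{enumerate}
\item[(i)] The class $\langle X\rangle$ depends only on the isomorphism class of $X$. It equals $[X]$ if $X$ is finitely generated.
\item[(ii)] If $X'$ is a submodule of $X$, then $X'$ and $X/X'$ are subfinite, and $\langle X\rangle=\langle X'\rangle+\langle X/X'\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Let $\iota_1:X\to Y_1$ and $\iota_2:X\to Y_2$ be embeddings in finitely generated modules, and form the finitely generated module
$$Z\ :=\ (Y_1\oplus Y_2)/\{(\iota_1(x),-\iota_2(x)) : x\in X\}.$$
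The natural map $Y_1\to Z$ is injective with cokernel $Y_2/\iota_2(X)$, and similarly with the indices exchanged. Hence
$$[Y_1]+[Y_2/\iota_2(X)]\ =\ [Z]\ =\ [Y_2]+[Y_1/\iota_1(X)],$$
which gives the first claim. For the second, take $Y=X$.

$(ii)$ If $X\subseteq Y$ with $Y$ finitely generated, then $X'\subseteq Y$ and $X/X'\subseteq Y/X'$. Now add the equations $\langle X'\rangle=[Y]-[Y/X']$ and $\langle X/X'\rangle=[Y/X']-[Y/X]$.
\end{proof}

\begin{lemma}\label{countable}
Suppose that $R^{\oplus(N+1)}$ embeds in $R^{\oplus N}$. Then every countably generated $R$-module embeds in a module with $N$ generators.
\end{lemma}

\begin{proof}
Set $P_0:=R^{\oplus N}$. Inductively, choose a submodule $P_{i+1}\oplus Q_{i+1}$ of $P_i$ with $P_{i+1}\cong R^{\oplus N}$ and $Q_{i+1}\cong R$. The sum $Q:=\sum_{i\geq1}Q_i$ is direct, so $Q\cong R^{(\infty)}$. A countably generated module is therefore isomorphic to $Q/L$ for some submodule $L$, and $Q/L\subseteq P_0/L$.
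\end{proof}

For the higher groups we need Quillen's Resolution Theorem. We state it in dual form, which is legitimate because an exact category and its opposite have the same $K$-groups \cite[\S2]{Q}.

\begin{theorem}\label{resolution}{\rm(Quillen, \cite[\S4, Theorem~3]{Q})}
Let $\mathcal{M}$ be a full subcategory, closed under extensions, of an essentially small exact category $\mathcal{C}$. Suppose that
\begin{enumerate}
\item[(a)] if $0\to X\to Y\to Z\to0$ is exact in $\mathcal{C}$ and $Y\in\mathcal{M}$, then $Z\in\mathcal{M}$;
\item[(b)] every $X\in\mathcal{C}$ is the first term of such a sequence with $Y\in\mathcal{M}$.
\end{enumerate}
Then the inclusion induces isomorphisms $K_n(\mathcal{M})\cong K_n(\mathcal{C})$ for all $n\geq0$.\qed
\end{theorem}

\begin{theorem}\label{vanish}
If every countably generated $R$-module is subfinite, then $\GG_n(R)=0$ for all $n\geq0$.
\end{theorem}

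\begin{proof}
The case $n=0$ needs only Lemma~\ref{class}. If $M$ is finitely generated, then $M^{(\infty)}$ is subfinite and isomorphic to $M\oplus M^{(\infty)}$. Thus $\langle M^{(\infty)}\rangle=[M]+\langle M^{(\infty)}\rangle$, and so $[M]=0$.

In general, let $\mathcal{C}$ be the category of countably generated $R$-modules. It is essentially small and closed under extensions in the category of all modules, so it is an exact category. The subcategory $\mathcal{M}(R)$ is closed under extensions and factor modules, and it satisfies condition (b) of Theorem~\ref{resolution} by hypothesis. Hence $\GG_n(R)\cong K_n(\mathcal{C})$.

Now $\Sigma:X\mapsto X^{(\infty)}$ is an exact functor from $\mathcal{C}$ to itself, and $\mathrm{id}\oplus\Sigma$ is naturally isomorphic to $\Sigma$. A direct sum of exact functors induces the sum of the corresponding maps on $K$-groups \cite[\S3]{Q}. Therefore $\mathrm{id}+\Sigma_*=\Sigma_*$ on $K_n(\mathcal{C})$, whence $K_n(\mathcal{C})=0$.
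\end{proof}

\section{Grothendieck groups and amenability}\label{nonamen}

Here we prove Theorem~\ref{introA}, along with its converse for group rings over commutative domains.

\subsection{Embeddings of free modules}
We need the embedding \eqref{into} over an arbitrary coefficient ring. When that ring is a domain it is supplied by \cite[Theorem~A]{KrL}, so a reader interested only in group algebras may pass to \S\ref{mainsec}. The combinatorial part of the proof below, including the next lemma, is due to Bartholdi \cite[\S2]{BK}. Our only change is to replace his generic matrices over a field by Vandermonde matrices which are invertible over a finite extension of $\ZZ$.

\begin{lemma}\label{cycles}{\rm(Bartholdi)}
Let $S$ be a set with $n\geq1$ elements. There is a family $(T_y)_{y\in Y}$ of subsets of $S$, with $1\leq|Y|\leq n!\,(1+\log n)$, such that
$$|\{y\in Y : T_y\cap I=\{s\}\}|\ =\ n!/|I|\qquad\text{whenever } s\in I\subseteq S.$$
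\end{lemma}

\begin{proof}
Let $Y$ be the set of pairs $y=(\pi,T_y)$, where $\pi\in\Sym(S)$ and $T_y$ is an orbit of $\pi$. There are $\binom{n}{j}(j-1)!\,(n-j)!=n!/j$ pairs with $|T_y|=j$, which gives the bound on $|Y|$. Deleting the elements outside $I$ from the cycle decomposition defines a map $\Sym(S)\to\Sym(I)$ whose fibres all have the same size. The $\pi$-orbit of $s$ meets $I$ in $\{s\}$ exactly when the image of $\pi$ fixes $s$, and this happens for $n!/|I|$ permutations $\pi$.
\end{proof}

\begin{proposition}\label{embed}
Let $G$ be a non-amenable group. There is an integer $N\geq1$ such that $R^{\oplus 2N}$ embeds in $R^{\oplus N}$ for every ring $\Lambda$ and every crossed product $R=\Lambda\ast G$.
\end{proposition}

\begin{proof}
Take $S_0$ and $\varepsilon$ as in \eqref{expand}, and choose $h$ with $(1+\varepsilon)^h\geq2(1+h\log|S_0|)$. Put $S:=S_0^h$ and $n:=|S|$. Let $(T_y)_{y\in Y}$ be given by Lemma~\ref{cycles}, and set $m:=2|Y|$. Then
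\begin{equation}\label{big}
n!\,|FS|\ \geq\ 2\,n!\,(1+\log n)|F|\ \geq\ m|F|\qquad\text{for every finite }F\subseteq G.
\end{equation}
Next let $q:=|S\times Y|$ and
$$\Omega\ :=\ \ZZ[z]\Big/\Big(1+z\prod_{i=1}^{q}(z^i-1)\Big).$$
The defining polynomial is monic, so $\Omega$ is a free $\ZZ$-module of finite rank $r\geq1$. The elements $z$ and $z^i-1$, for $1\leq i\leq q$, are units of $\Omega$. Label the powers $z,\dots,z^q$ as $\theta_{s,y}$, for $(s,y)\in S\times Y$. The difference of any two of them with distinct labels is then a unit.

Set $R':=\Omega\otimes_{\ZZ}R$. This is a $G$-graded $\Omega$-algebra, and it is free of rank $r$ as a left $R$-module. Define a homomorphism of left $R$-modules $\Theta:(R')^{\oplus m}\to(R')^{\oplus Y}$ by
$$\Theta(v_0,\dots,v_{m-1})_y\ :=\ \sum_{s\in T_y}\ \sum_{j=0}^{m-1}\theta_{s,y}^{\,j}\,v_j\,\overline{s}.$$
It suffices to show that $\Theta$ is injective, for we may then take $N=r|Y|$.

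Suppose that $\Theta(v)=0$ with $v\neq0$. Write $v_{j,g}$ for the component of $v_j$ of degree $g$, and let $F$ be the non-empty finite set of those $g$ for which some $v_{j,g}\neq0$. For $g\in G$ and $f\in F$ define
$$I_g:=\{s\in S: gs^{-1}\in F\}\quad\text{and}\quad J_f:=\{(s,y)\in S\times Y: T_y\cap I_{fs}=\{s\}\}.$$
Since $s\in I_{fs}$, Lemma~\ref{cycles} and \eqref{big} give
$$\sum_{f\in F}|J_f|\ =\ \sum_{f\in F}\sum_{s\in S}\frac{n!}{|I_{fs}|}\ =\ \sum_{g\in FS}\ \sum_{s\in I_g}\frac{n!}{|I_g|}\ =\ n!\,|FS|\ \geq\ m|F|.$$
Fix $f\in F$ with $|J_f|\geq m$. If $(s,y)\in J_f$, then only the term indexed by $s$ contributes to the component of $\Theta(v)_y$ of degree $fs$. Cancelling the unit $\overline{s}$, we obtain
$$\sum_{j=0}^{m-1}\theta_{s,y}^{\,j}\,v_{j,f}\ =\ 0\qquad\text{for all }(s,y)\in J_f.$$
Any $m$ of these equations have a Vandermonde matrix whose determinant is a unit of $\Omega$. Hence $v_{j,f}=0$ for all $j$, contradicting $f\in F$.
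\end{proof}

\subsection{The vanishing theorem}\label{mainsec}
The amenable half of the theorem is known. It is due to L\"uck \cite{L1} when $k=\CC$ and to Elek \cite{El} when $G$ is finitely generated; see Li and Liang \cite{LL} for a more general theory. We give a short proof in the generality that we need. Its counting step is the one familiar from Shearer's entropy inequality.

\begin{lemma}\label{rank}
If $G$ is amenable, there is a homomorphism $\rho:\GG_0(kG)\to\mathbb{R}$ with $\rho[kG]=1$.
\end{lemma}

\begin{proof}
Fix a net $(F_i)$ as in \eqref{folner}, and take all limits along an ultrafilter containing its tails. For a finite dimensional subspace $V$ of a $kG$-module and a finite set $F\subseteq G$, write $FV:=\sum_{g\in F}gV$, and set
$$\rho(V)\ :=\ \lim\ \dim(F_iV)/|F_i|.$$
If $V'$ is a finite dimensional subspace of $kG\cdot V$, then $V'\subseteq SV$ for some finite $S$. Thus $\dim F_iV'\leq\dim F_iV+|F_iS\setminus F_i|\dim V$, and so $\rho(V')\leq\rho(V)$. For a finitely generated module $M$ we may therefore define $\rho(M):=\rho(V)$, where $V$ is any finite dimensional generating subspace. Clearly $\rho(kG)=1$.

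Let $0\to M'\to M\to M''\to0$ be exact in $\mathcal{M}(kG)$. Choose finite dimensional generating subspaces $V'\subseteq V$ of $M'$ and $M$, and let $V''$ be the image of $V$ in $M''$. Then $\dim FV\geq\dim FV'+\dim FV''$ for all $F$, so $\rho(M)\geq\rho(M')+\rho(M'')$.

For the reverse inequality, take non-empty finite sets $E,F\subseteq G$, and put $W:=EV\cap M'$ and $U:=FE^{-1}W$. Starting from $U$, add the subspaces $gV$, for $g\in F$, one at a time, and let $d_g$ be the increase in dimension when $gV$ is added. Omitting earlier summands cannot decrease this number. So, for $u\in FE^{-1}$,
$$\sum_{g\in F\cap uE}d_g\ \leq\ \dim\big((uEV+U)/U\big)\ \leq\ \dim EV-\dim W\ =\ \dim EV''.$$
Each $g\in F$ lies in $uE$ for exactly $|E|$ elements $u\in FE^{-1}$. Summing over $u$ gives
$$\dim FV\ \leq\ \dim U+\sum_{g\in F}d_g\ \leq\ \dim F(E^{-1}W)+|FE^{-1}|\,\frac{\dim EV''}{|E|}.$$
Put $F=F_i$, divide by $|F_i|$ and pass to the limit. As $E^{-1}W\subseteq M'$, we get $\rho(M)\leq\rho(M')+\dim(EV'')/|E|$. Finally, letting $E$ run through the $F_i$ shows that $\rho(M)\leq\rho(M')+\rho(M'')$.
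\end{proof}

The following result contains Theorem~\ref{introA}.

\begin{theorem}\label{main}
Let $G$ be a group and $\Lambda$ a ring.
\begin{enumerate}
\item[(i)] If $G$ is not amenable, then $\GG_n(\Lambda\ast G)=0$ for every crossed product $\Lambda\ast G$ and all $n\geq0$.
\item[(ii)] If $\Lambda$ is a commutative domain, the following are equivalent:
\begin{enumerate}
\item[(a)] $G$ is amenable;
\item[(b)] $[\Lambda G]$ has infinite order in $\GG_0(\Lambda G)$;
\item[(c)] $[\Lambda G]\neq0$ in $\GG_0(\Lambda G)$;
\item[(d)] $\GG_n(\Lambda G)\neq0$ for some $n\geq0$;
\item[(e)] some countably generated $\Lambda G$-module is not subfinite.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
$(i)$ By Proposition~\ref{embed} and Lemma~\ref{countable}, every countably generated module over $\Lambda\ast G$ is subfinite. Now apply Theorem~\ref{vanish}.

\medskip
\noindent$(ii)$ $(a)\Longrightarrow(b)$: Let $k$ be the field of fractions of $\Lambda$. Since $kG$ is flat over $\Lambda G$, there is a homomorphism $\GG_0(\Lambda G)\to\GG_0(kG)$ taking $[\Lambda G]$ to $[kG]$. The latter class has infinite order by Lemma~\ref{rank}.

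\noindent$(b)\Longrightarrow(c)\Longrightarrow(d)$: These are trivial.

\noindent$(d)\Longrightarrow(e)$: This is Theorem~\ref{vanish}.

\noindent$(e)\Longrightarrow(a)$: This was shown in the proof of $(i)$.
\end{proof}

\begin{remarks}\label{mainrem}
$(i)$ Infinitely presented modules are essential to Theorem~\ref{main}. If $G$ is free then $kG$ is a free ideal ring, so every finitely presented module has a resolution of length at most one by free modules of finite rank. The Grothendieck group of finitely presented $kG$-modules is therefore infinite cyclic, although $\GG_0(kG)=0$ when $G$ is non-abelian.

$(ii)$ It is conjectured that one can take $N=1$ in Proposition~\ref{embed} when $R=\ZZ G$; see \cite[Conjecture~0.1]{KrL}. We neither prove nor use this.
\end{remarks}

\section{The Cartan map for amenable groups}\label{cartan}

We now construct the two examples announced in Theorem~\ref{introB}. The two subsections are independent.

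\subsection{Failure of injectivity}\label{injsec}
For amenable $G$, the module $(\CC G)^{(\infty)}$ is never subfinite, since otherwise Lemma~\ref{class} would give $[\CC G]=0$. Other infinite direct sums can be subfinite, however, and we use one of them to produce a relation among projective modules. We first work over a simpler ring.

Let $C=\langle c\rangle$ be cyclic of order $6$ and let $\zeta\in\CC$ be a primitive sixth root of unity. Let $B:=\CC[z_1,z_2,\dots]$, and let $T:=B\ast C$ be the skew group ring in which $cz_ic^{-1}=\zeta z_i$ for all $i$. Then $B$ is a cyclic $T$-module, with $c$ acting by this automorphism, and every monomial ideal of $B$ is a $T$-submodule. Given a $T$-module $M$ and $j\in\ZZ$, write $M(j)$ for the same $B$-module with the action of $c$ multiplied by $\zeta^j$. Set
$$M_n\ :=\ B/(z_1,\dots,z_n)\quad(n\geq0)\qquad\text{and}\qquad D\ :=\ \bigoplus_{n\geq0}M_n(n),$$
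so that $M_0=B$.

\begin{lemma}\label{Dsub}
The $T$-module $D$ is subfinite.
\end{lemma}

\begin{proof}
For $n\geq2$ let $w_n:=z_1\cdots z_{n-2}\,z_{n-1}^2$, a monomial of degree $n$. Let $I$ be the ideal of $B$ generated by the monomials $z_iw_n$ with $n\geq2$ and $1\leq i\leq n$. Multiplication by $w_n$ defines a $T$-homomorphism $M_n(n)\to B/I$. We claim that the sum
\begin{equation}\label{sum}
\bigoplus_{n\geq2}M_n(n)\ \longrightarrow\ B/I
\end{equation}
of these maps is injective.

Let $u$ be a monomial in $z_{n+1},z_{n+2},\dots$. If $2\leq m<n$ then $w_m$ does not divide $w_nu$, because $z_{m-1}$ occurs in $w_nu$ only to the first power. If $m>n$ then again $w_m$ does not divide $w_nu$, because $z_n$ divides $w_m$ but not $w_nu$. Nor does $z_iw_n$ divide $w_nu$ for $i\leq n$. Hence, as $n$ and $u$ vary, the monomials $w_nu$ are distinct and lie outside $I$. So \eqref{sum} takes a $\CC$-basis to a linearly independent set, proving the claim. It follows that $D$ embeds in $B\oplus M_1(1)\oplus B/I$.
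\end{proof}

\begin{proposition}\label{relation}
In $\GG_0(T)$ we have $[B(4)]+[B(3)]=[B(1)]+[B]$.
\end{proposition}

\begin{proof}
The functor $M\mapsto M(1)$ induces an automorphism $\chi$ of $\GG_0(T)$ with $\chi^6=1$, and $\langle X(1)\rangle=\chi\langle X\rangle$ for every subfinite $X$. Multiplication by $z_{n+1}$ gives exact sequences of $T$-modules
$$0\longrightarrow M_n(n+2)\longrightarrow M_n(n+1)\longrightarrow M_{n+1}(n+1)\longrightarrow0.$$
Their direct sum over $n\geq0$ is an exact sequence
$$0\longrightarrow D(2)\longrightarrow D(1)\longrightarrow D/M_0\longrightarrow0.$$
By Lemmas~\ref{Dsub} and~\ref{class}, $(\chi-\chi^2)\langle D\rangle=\langle D\rangle-[B]$; that is,
$$[B]\ =\ (\chi^2-\chi+1)\langle D\rangle.$$
Since $(\chi^4+\chi^3-\chi-1)(\chi^2-\chi+1)=\chi^6-1=0$, we conclude that $(\chi^4+\chi^3-\chi-1)[B]=0$.
\end{proof}

Now let $A:=\bigoplus_{i\in\ZZ}E_i$, where each $E_i$ is a copy of the additive group $\ZZ[\zeta]\cong\ZZ^2$, and set
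\begin{equation}\label{group}
G\ :=\ A\rtimes(C\times\langle t\rangle).
\end{equation}
Here $c$ acts on each $E_i$ as multiplication by $\zeta$, while $t$ has infinite order and shifts $E_i$ to $E_{i+1}$. The group $G$ is metabelian and is generated by $c$, $t$ and one element of $E_0$. The subgroup $A\rtimes\langle t\rangle$ is torsion-free of index $6$.

\begin{theorem}\label{notinj}
For the group $G$ of \eqref{group}, the kernel of the Cartan map $\KK_0(\CC G)\to\GG_0(\CC G)$ contains an element of infinite order.
\end{theorem}

\begin{proof}
Let $V_j$ be the one dimensional $\CC C$-module on which $c$ acts as $\zeta^j$. Put $P_j:=\CC G\otimes_{\CC C}V_j$ and
$$\eta\ :=\ [P_4]+[P_3]-[P_1]-[P_0]\ \in\ \KK_0(\CC G).$$
The projection $G\to C$ induces a homomorphism $\KK_0(\CC G)\to\KK_0(\CC C)$ taking $[P_j]$ to $[V_j]$. As $\KK_0(\CC C)$ is free abelian on $[V_0],\dots,[V_5]$, the element $\eta$ has infinite order.

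For $i\geq1$, choose a non-identity element $a_i\in E_i$ and set
$$z_i\ :=\ \sum_{j=0}^{5}\zeta^{-j}\,c^ja_ic^{-j}\ \in\ \CC E_i.$$
Then $cz_ic^{-1}=\zeta z_i$. The six group elements in the sum are distinct, so $z_i$ is a non-scalar element of the domain $\CC E_i$. Thus $\CC[z_i]$ is a polynomial ring, over which $\CC E_i$ is torsion-free and hence flat. Put $A_+:=\bigoplus_{i\geq1}E_i$. Taking tensor products over $\CC$ and a direct limit, we see that the $z_i$ generate a copy of $B$ over which $\CC A_+$ is flat.

Consequently $T$ is a subring of $\CC[A_+\rtimes C]$, and $\CC[A_+\rtimes C]\cong\CC A_+\otimes_BT$ is a flat right $T$-module. So is $\CC G$, being free over $\CC[A_+\rtimes C]$. Since $B(j)\cong T\otimes_{\CC C}V_j$, the resulting homomorphism $\GG_0(T)\to\GG_0(\CC G)$ takes $[B(j)]$ to $[P_j]$. By Proposition~\ref{relation}, the image of $\eta$ in $\GG_0(\CC G)$ is zero.
\end{proof}

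\subsection{Failure of surjectivity}\label{surjsec}
Fix $\ell\geq2$. For the rest of the paper, unless stated otherwise,
$$G\ :=\ \langle x,t\mid txt^{-1}=x^\ell\rangle\ =\ A\rtimes\langle t\rangle,\qquad\text{where}\quad A:=\{x^q: q\in\ZZ[1/\ell]\}.$$
Put $\Lambda:=\CC A$ and $R:=\CC G=\Lambda[t^{\pm1};\sigma]$, where $\sigma(x^q)=x^{\ell q}$. As a skew Laurent extension of a commutative domain, $R$ is an Ore domain. An $R$-module is called \emph{torsion} if each of its elements has non-zero annihilator in $R$.

We will attach a divisor class to each finitely generated $R$-module, imitating the classical construction for integrally closed noetherian domains \cite[Chapter~VII, \S4]{Bo}. The automorphisms of $\CC$ will then show that certain classes do not come from finitely presented modules.

Let $\Psi$ be the set of $\CC$-algebra homomorphisms $\psi:\Lambda\to\CC$ such that $\psi(x)$ is transcendental over $\mathbb{Q}$. Each $\psi\in\Psi$ is injective on $A$, because every non-trivial subgroup of $A$ meets $\langle x\rangle$ non-trivially. Set
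$$S_\psi\ :=\ R/R\ker\psi.$$
The images of the $t^n$ form a basis of $S_\psi$, on which $\Lambda$ acts through the distinct characters $\psi\sigma^{-n}$. It follows that $S_\psi$ is a simple torsion module, and that
\begin{equation}\label{iso}
S_\varphi\cong S_\psi\quad\Longrightarrow\quad\varphi=\psi\sigma^n\ \text{ for some }n\in\ZZ.
\end{equation}
Let $\mathcal{S}$ be the set of isomorphism classes of these modules. Every transcendental number occurs as some $\psi(x)$, so $|\mathcal{S}|=2^{\aleph_0}$.

Given $S\in\mathcal{S}$ and an $R$-module $M$, let $\mu(S,M)$ be the supremum of the number of factors isomorphic to $S$ in a finite chain of submodules of $M$. If $M'\subseteq M$, then
\begin{equation}\label{muadd}
\mu(S,M)\ =\ \mu(S,M')+\mu(S,M/M').
\end{equation}
Indeed, chains in $M'$ and $M/M'$ can be concatenated. Conversely, each simple factor of a chain in $M$ reappears in the corresponding place in one of the two induced chains.

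The modules in the next result need not have finite length.

\begin{proposition}\label{finite}
If $M$ is a finitely generated torsion $R$-module and $\psi\in\Psi$, then $\mu(S_\psi,M)<\infty$.
\end{proposition}

\begin{proof}
Let $O$ be the localisation of $\Lambda$ at $\ker\psi$, and write $X_\psi:=O\otimes_\Lambda X$ for a $\Lambda$-module $X$. We need two facts about $O$.

\begin{sublemma}\label{dvr}
The ring $O$ is a discrete valuation ring. If $0\neq f\in\Lambda$, then $\sigma^n(f)$ is a unit of $O$ for all but finitely many $n\in\ZZ$.
\end{sublemma}

\begin{proof}
Any non-zero $f\in\Lambda$ is a Laurent polynomial $p(w)$ in some $w=x^{1/\ell^j}$. The element $\pi:=x-\psi(x)=w^{\ell^j}-\psi(w)^{\ell^j}$ has a simple zero at $w=\psi(w)$. Hence $f$ is a unit of $O$ times a power of $\pi$, which proves the first claim. Moreover $\psi(\sigma^n(f))=p(\psi(\sigma^n(w)))$, and the numbers $\psi(\sigma^n(w))$ are distinct because $\psi$ is injective on $A$. Only finitely many of them can be zeros of $p$.
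\end{proof}

The module $M$ is a factor of a finite direct sum of modules $R/R\alpha$ with $\alpha\neq0$. By \eqref{muadd} we may thus assume that
$$M=R/R\alpha,\qquad\alpha=f_0+f_1t+\dots+f_dt^d,\qquad f_i\in\Lambda,\quad f_0f_d\neq0.$$
Let $m_n$ be the image of $t^n$ in $M$. These elements generate $M$ over $\Lambda$ and satisfy
\begin{equation}\label{rec}
\sigma^n(f_0)\,m_n+\dots+\sigma^n(f_d)\,m_{n+d}\ =\ 0\qquad(n\in\ZZ).
\end{equation}
The highest and lowest powers of $t$ in a non-zero element of $R\alpha$ differ by at least $d$, so any $d$ consecutive $m_n$ are independent over $\Lambda$. By \eqref{rec}, the factor of $M$ by $\Lambda m_0+\dots+\Lambda m_{d-1}$ is a torsion $\Lambda$-module. Hence $M$ has rank $d$ over $\Lambda$.

By Sublemma~\ref{dvr}, there is $n_0\geq1$ such that $\sigma^n(f_0)$ and $\sigma^n(f_d)$ are units of $O$ whenever $|n|\geq n_0$. It follows from \eqref{rec} that $M_\psi$ is generated over $O$ by the $m_n$ with $|n|\leq n_0+d$. It also follows that the submodule
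$$U\ :=\ Om_n+\dots+Om_{n+d-1}\ \subseteq\ M_\psi$$
is the same for all $n\geq n_0$. (If $d=0$ then $U=0$.) As $U$ is free of rank $d$, the $O$-module $M_\psi/U$ is finitely generated and torsion. So it has finite length, say $b$.

Let $X'\subset X$ be $R$-submodules of $M$ with $X/X'\cong S_\psi$. We claim that
\begin{equation}\label{meet}
X'_\psi\cap U\ =\ X_\psi\cap U.
\end{equation}
Since $S_\psi$ is a torsion $\Lambda$-module, $X'$ and $X$ have the same rank $e$ over $\Lambda$. Choose $\Lambda$-independent elements $u_1,\dots,u_e\in X'$. After multiplying them by non-zero elements of $\Lambda$, we can write $u_i=\sum_{j=0}^{d-1}c_{ij}m_j$ with $c_{ij}\in\Lambda$. Some $e\times e$ minor $\Delta$ of $(c_{ij})$ is non-zero, and by Sublemma~\ref{dvr} we can pick $n\geq n_0$ such that $\sigma^n(\Delta)$ is a unit of $O$. The elements
$$t^nu_i\ =\ \sum_{j=0}^{d-1}\sigma^n(c_{ij})\,m_{n+j}\ \in\ X'$$
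then generate a direct summand $W$ of $U$ of rank $e$. Now $W\subseteq X'_\psi\cap U\subseteq X_\psi\cap U$, the last module has rank at most $e$, and $U/W$ is torsion-free. So these three modules coincide, proving \eqref{meet}.

On the other hand $X_\psi/X'_\psi\cong(S_\psi)_\psi\neq0$, because $S_\psi$ contains a copy of $\Lambda/\ker\psi$. By \eqref{meet} and the modular law, $X'_\psi+U\subsetneq X_\psi+U$. Thus each factor $S_\psi$ in a chain of submodules of $M$ gives a proper inclusion in the induced chain in $M_\psi/U$. Therefore $\mu(S_\psi,M)\leq b$.
\end{proof}

Let $\ZZ^{\mathcal{S}}$ be the group of \emph{all} functions $\mathcal{S}\to\ZZ$. By Proposition~\ref{finite}, a finitely generated torsion module $M$ has a \emph{divisor} $\dv M\in\ZZ^{\mathcal{S}}$, namely $S\mapsto\mu(S,M)$. By \eqref{muadd}, $\dv$ is additive on short exact sequences of such modules.

A field automorphism $\tau$ of $\CC$ acts on $R$ through the coefficients. Twisting by this ring automorphism is a self-equivalence $M\mapsto{}^\tau\!M$ of the category of $R$-modules, which takes $R^{\oplus n}/L$ to $R^{\oplus n}/\tau(L)$. In particular ${}^\tau\!S_\psi\cong S_{\tau\psi}$, where $\tau\psi\in\Psi$ is defined by $a\mapsto\tau(\psi(a))$ for $a\in A$. So $\Aut(\CC)$ acts on $\mathcal{S}$. Define a subgroup of $\ZZ^{\mathcal{S}}$ by
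$$\mathcal{D}\ :=\ \{\delta\in\ZZ^{\mathcal{S}}:\ \delta\text{ is }\Aut(\CC/k)\text{-invariant for some finitely generated subfield }k\subset\CC\}.$$

\begin{lemma}\label{galois}
\begin{enumerate}
\item[(i)] If $M$ is a finitely presented torsion module, then $\dv M\in\mathcal{D}$.
\item[(ii)] No non-zero element of $\mathcal{D}$ has finite support.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ The coefficients occurring in a finite presentation of $M$ generate a finitely generated field $k$. If $\tau\in\Aut(\CC/k)$ then ${}^\tau\!M\cong M$, so $\mu({}^\tau\!S,M)=\mu({}^\tau\!S,{}^\tau\!M)=\mu(S,M)$ for all $S\in\mathcal{S}$.

$(ii)$ If this fails, then some $S_\psi$ has a finite orbit under $\Aut(\CC/k)$, with $k$ finitely generated. Enlarge $k$ so that $\psi(x)\in k$. Suppose that $\tau\in\Aut(\CC/k)$ fixes the class of $S_\psi$. Then $\tau\psi=\psi\sigma^n$ for some $n$, by \eqref{iso}. Evaluating at $x$ gives $\psi(x)=\psi(x^{\ell^n})$, so $n=0$ and $\tau\psi=\psi$. Hence $\psi$ itself has a finite orbit, of size $h$ say.

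The numbers $\psi(x^{1/\ell^j})$ are algebraic over $k$, and every $k$-conjugate of such a number is its image under some element of $\Aut(\CC/k)$. So the fields $k(\psi(x^{1/\ell^j}))$ all have degree at most $h$ over $k$. They form an ascending chain, whose union $k'$ is therefore a finitely generated field.

Extend $\psi(x)$ to a transcendence basis of $k'$ over $\mathbb{Q}$. Then $k'$ is a finite extension of the rational function field on this basis. Extending the $\psi(x)$-adic valuation of that field, we obtain a discrete valuation $\nu:(k')^\times\to\ZZ$ with $\nu(\psi(x))\neq0$. But $\psi(x)$ is an $\ell^j$-th power in $k'$ for every $j$, a contradiction.
\end{proof}

\begin{theorem}\label{notsurj}
Let $G=\langle x,t\mid txt^{-1}=x^\ell\rangle$ with $\ell\geq2$. The classes $[S]$, for $S\in\mathcal{S}$, are $\ZZ$-linearly independent in $\GG_0(\CC G)$ modulo the subgroup generated by the classes of finitely presented modules. In particular, the cokernel of the Cartan map contains a free abelian group of rank $2^{\aleph_0}$.
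\end{theorem}

\begin{proof}
Let $M$ be a finitely generated $R$-module. As $R$ is an Ore domain, a maximal independent subset of a finite generating set spans a free submodule $L$ of finite rank such that $M/L$ is torsion. For any $L$ with these properties, set
$$\gamma(M)\ :=\ \dv(M/L)+\mathcal{D}\ \in\ \ZZ^{\mathcal{S}}/\mathcal{D}.$$

We first check that this does not depend on $L$. Let $L'$ be a second choice. Multiplying the members of a basis of $L$ by suitable non-zero elements of $R$ gives a third choice $L''\subseteq L\cap L'$. The torsion modules $L/L''$ and $L'/L''$ are finitely presented. So, by Lemma~\ref{galois}(i), both $\dv(M/L)$ and $\dv(M/L')$ are congruent to $\dv(M/L'')$ modulo $\mathcal{D}$.

Next let $0\to M_1\to M\to M_2\to0$ be exact in $\mathcal{M}(R)$, and choose $L_i\subseteq M_i$ as above. Let $L\subseteq M$ be generated by $L_1$ together with lifts of a basis of $L_2$. Then $L$ is free of finite rank, $L\cap M_1=L_1$, and
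$$0\longrightarrow M_1/L_1\longrightarrow M/L\longrightarrow M_2/L_2\longrightarrow0$$
is an exact sequence of finitely generated torsion modules. Thus $\gamma(M)=\gamma(M_1)+\gamma(M_2)$, and $\gamma$ induces a homomorphism $\GG_0(R)\to\ZZ^{\mathcal{S}}/\mathcal{D}$.

If $M$ is finitely presented then so is $M/L$, whence $\gamma(M)=0$ by Lemma~\ref{galois}(i). If $S\in\mathcal{S}$ then $\gamma(S)$ is the class of the characteristic function of $\{S\}$, and these classes are linearly independent by Lemma~\ref{galois}(ii). This proves the first assertion. The second follows because finitely generated projective modules are finitely presented.
\end{proof}

\begin{remarks}\label{final}
$(i)$ The choice of order $6$ in \S\ref{injsec} was suggested by a result of Atiyah \cite{At}: the kernel of the map from the representation ring of a finite group to its completion at the augmentation ideal consists of the virtual characters vanishing on all elements of prime power order. The virtual character of $[V_4]+[V_3]-[V_1]-[V_0]$ is one of these.

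$(ii)$ Moody's Induction Theorem \cite{Mo} shows that, when $G$ is polycyclic-by-finite, $\GG_0(\CC G)$ is generated by the classes of modules induced from finite subgroups. That theorem underlies the computation of Goldie ranks for elementary amenable groups in \cite{KLM}. By Theorem~\ref{notsurj}, its conclusion does not extend to torsion-free finitely presented metabelian groups, even after tensoring with $\mathbb{Q}$.
\end{remarks}

Theorem~\ref{main} shows that the Cartan map of $\CC G$ can be injective only if $G$ is amenable. We do not know how small the class of groups for which it is bijective really is.

\begin{question}
Let $G$ be a finitely generated group such that $\KK_0(\CC G)\to\GG_0(\CC G)$ is an isomorphism. Must $\CC G$ be noetherian?
\end{question}

\end{document}
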